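# Stability in the optimal entropy inequality for the porous medium equation with fractional pressure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the inequality $2\mathcal F\le\mathcal D$ between the relative entropy and the entropy production of the porous medium equation with pressure $(-\Delta)^{-s}\rho$, for all $n\ge2$ and $s\in(0,1)$. The main result is a stability estimate in the strongest possible form: for centered densities supported in a given ball, the deficit $\mathcal D-2\mathcal F$ is comparable to $\mathcal D$ itself. The proof also establishes the inequality without any condition on the support and identifies the optimal functions of its scale invariant form. It relies on a decomposition into equilibrium measures and on a *carré du champ* identity in the half-space. Consequences for rates of convergence are given.

## 1. Introduction and main results

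Let us fix $n\ge2$ and $s\in(0,1)$, and write $\lambda=n-2s$, $N=\lambda+2$. The Riesz potential of a density or measure $\rho$ on $\mathbb R^n$ is
$$U^\rho=\mathsf k\,|x|^{-\lambda}*\rho,\qquad \mathsf k=\frac{\Gamma(\frac n2+1)}{\lambda\,\Gamma(s)\,\Gamma(\frac\lambda2+2)},$$
a positive multiple of $(-\Delta)^{-s}\rho$. Caffarelli and Vázquez [CV1] introduced the equation
$$\partial_t\rho=\nabla\cdot(\rho\,\nabla U^\rho).\tag{1}$$
With $L=(1+Nt)^{1/N}$, $\mathsf t=\log L$ and $\rho(t,x)=L^{-n}\varrho(\mathsf t,x/L)$, it becomes
$$\partial_{\mathsf t}\varrho=\nabla\cdot\big(\varrho\,(\nabla U^\varrho+x)\big).\tag{2}$$
The stationary state of (2) is the *Barenblatt profile* $\rho_\infty$, the probability density proportional to $(1-|x|^2)_+^{1-s}$; see [CV2, BIK]. We set
$$\mathcal E[\rho]=\frac12\int U^\rho\rho\,dx,\qquad\mathcal I[\rho]=\int|\nabla U^\rho|^2\rho\,dx,$$
and define the *relative entropy* and the *entropy production* by
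$$\mathcal F[\rho]=\mathcal E[\rho]+\frac12\int|x|^2\rho\,dx-\frac{nN}{2\lambda(N+2)},\qquad\mathcal D[\rho]=\int|\nabla U^\rho+x|^2\rho\,dx.$$
Then $\mathcal F[\rho]\ge\mathcal E[\rho-\rho_\infty]$, which is a multiple of $\|\rho-\rho_\infty\|^2_{\dot H^{-s}}$.

Let $\mathscr P$ be the set of bounded probability densities with $\nabla U^\rho\in L^2(\mathbb R^n)$. For $\rho\in\mathscr P$ with finite second moment, the virial identity $\int x\cdot\nabla U^\rho\,\rho\,dx=-\lambda\,\mathcal E[\rho]$ gives the following expression of the *deficit*:
$$\mathfrak d[\rho]:=\mathcal D[\rho]-2\mathcal F[\rho]=\mathcal I[\rho]-2(\lambda+1)\,\mathcal E[\rho]+\frac{nN}{\lambda(N+2)}.\tag{3}$$

For local diffusions, the *carré du champ* method [BE] shows that the analogous deficit is nonnegative [CT, O]. This is equivalent to an optimal Gagliardo–Nirenberg inequality [DD]. Stability with respect to the entropy production was obtained for fast diffusion, under a tail condition, in [BDNS].

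Much less is available for fractional operators. Dolbeault and Zhang [DZ] proved optimal interpolation inequalities with remainder terms on the sphere by spectral methods. They pointed out that the entropy method had only one fractional counterpart, the one-dimensional result of Carrillo, Huang, Santos and Vázquez [CHSV]. There $\mathfrak d\ge0$ is deduced from displacement convexity, as in [LP] for the logarithmic kernel. This convexity is lost when $n\ge2$, and even the sign of $\mathfrak d$ is left as an open problem in [CHSV, Section 2].

Our main result determines the size of the deficit.

**Theorem 1.** *Let $n\ge2$, $s\in(0,1)$ and $R>0$. There is $\kappa=\kappa(n,s,R)\in(0,1)$ such that every $\rho\in\mathscr P$ supported in $\{|x|\le R\}$ with $\int x\,\rho\,dx=0$ satisfies*
$$\kappa\,\mathcal D[\rho]\le\mathcal D[\rho]-2\mathcal F[\rho]\le\mathcal D[\rho].\tag{4}$$

Because the estimate is two-sided, neither the distance nor its exponent can be improved. It implies $\mathfrak d[\rho]\ge2\kappa\,\mathcal E[\rho-\rho_\infty]$, a quadratic stability estimate in $\dot H^{-s}$. Both the centering and some restriction on the tails are necessary, as we show in Section 5.

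On the way we obtain the underlying inequality, with no restriction on the support.

**Theorem 2.** *Let $n\ge2$ and $s\in(0,1)$. Every $\rho\in\mathscr P$ satisfies*
$$\mathcal I[\rho]\ge\frac n{N+2}\Big(\frac{\lambda(N+2)}n\,\mathcal E[\rho]\Big)^{2+\frac2\lambda},\tag{5}$$
*with equality if and only if $\rho=r^{-n}\rho_\infty((\cdot-x_0)/r)$ for some $r>0$ and $x_0\in\mathbb R^n$. In particular $\mathcal D[\rho]\ge2\mathcal F[\rho]$.*

By a *solution* of (1) we mean a distributional solution which is continuous on $[0,\infty)$ for the Wasserstein distance $W_2$ and satisfies
$$\mathcal E[\rho(t)]\le\mathcal E[\rho(0)]<\infty,\qquad\|\rho(t)\|_\infty\le C\,t^{-n/N},\qquad\nabla U^\rho\in L^2_{\rm loc}((0,\infty);L^2).$$
By [LMS, Theorem 1.1], such a solution exists for every initial probability measure with finite energy and finite second moment.

**Corollary 3.** *For every solution and every $\mathsf t\ge0$,*
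$$W_2^2(\varrho(\mathsf t),\rho_\infty)\le2\mathcal F[\varrho(\mathsf t)]\le2\mathcal F[\rho(0)]\,e^{-2\mathsf t}.$$
*If $\rho(0)$ is centered and the supports of $\varrho(\mathsf t)$ remain in $\{|x|\le R\}$, the rate $2$ can be replaced by $2/(1-\kappa)$. When $s>1/2$, such an $R$ exists as soon as $\rho(0)$ is compactly supported.*

In Section 2 we write $\rho$ as a superposition of equilibrium measures, as Buyarov and Rakhmanov did for logarithmic potentials [BR], and we prove a gradient estimate. Section 3 treats each equilibrium measure by a Bochner computation for the extension problem of [CS]. This computation is in the spirit of the subharmonicity theorems of Stein–Weiss type [MS] and of the monotonicity formulas of [C, AM]. The extension has also been used recently for capacity inequalities in [CL, De].

The Bochner formula has the right sign only if $s\le1/2$, the same restriction as in [CL]. We remove it by adding a current of Rellich type. The resulting remainder is coercive, and Section 4 deduces Theorem 1 from it. The algebra is carried out in the Appendix.

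## 2. Potentials and equilibrium measures

### 2.1. The extension

Points of the upper half-space are denoted by $X=(x,y)$, and $e=(0,1)$. The subscript $y$ labels the last component of a vector. Let
$$a=1-2s,\qquad\delta=1+a,\qquad\operatorname{div}_aJ=y^{-a}\operatorname{div}(y^aJ),\qquad\mathcal L=\operatorname{div}_a\nabla.$$
We extend potentials by $U^\sigma(X)=\mathsf k\int|X-(x',0)|^{-\lambda}d\sigma(x')$. Then $\mathcal LU^\sigma=0$ and $-y^a\partial_yU^\sigma=\mathsf c\,\sigma*\varphi_y$. Here $\mathsf c=\mathsf c(n,s)>0$, and $\varphi_y$ is the probability density proportional to $(|x|^2+y^2)^{-N/2}$. With $d\mu=y^a\,dX/\mathsf c$, Green's formula reads
$$\int\nabla U^\sigma\cdot\nabla\phi\,d\mu=\int\phi(\cdot,0)\,d\sigma,\qquad\int|\nabla U^\sigma|^2d\mu=2\,\mathcal E[\sigma].\tag{6}$$

We use two classical facts [L, Chapters I and II].

- A compact set $K$ of positive capacity carries an equilibrium measure $\omega_K$. Its potential $h_K$ satisfies $h_K\le1$, with equality on $K$ up to a polar set. The measure $\omega_K$ is weakly continuous along decreasing sequences of compact sets.
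- (Domination principle.) Let $\sigma,\sigma'\ge0$, with $\sigma$ of finite energy, and let $c\ge0$. If $U^\sigma\le U^{\sigma'}+c$ holds $\sigma$-almost everywhere, then it holds everywhere.

We define the radius $r=r(K)$ by $\omega_K(K)=\frac{\lambda N}n\,r^\lambda$, and we write $\hat\omega_K=\omega_K/\omega_K(K)$.

### 2.2. Balls and Barenblatt profiles

For $z>0$ let $\varpi(z)=\frac12\lambda N\mathsf k\,(1+z)^{-n/2}z^{s-1}$ and
$$H(z)=\frac\lambda n\int_z^\infty\varpi,\qquad A(z)=\int_z^\infty\frac{\varpi(z')}{1+z'}\,dz',\qquad B(z)=\int_z^\infty\frac{\varpi(z')}{z'}\,dz'.$$
The value of $\mathsf k$ ensures that $H(0)=A(0)=1$. We write $(A_i,d_i)=(A,1+z)$ for $i\le n$ and $(A_y,d_y)=(B,z)$.

**Lemma 4.** *Let $\epsilon=z/(1+z)$, $\eta=A/B$ and $\theta=2z\varpi/\int_0^z\varpi$. Then*
$$nA+\delta B=2\varpi,\qquad\epsilon\le\eta\le\tfrac12(1+\epsilon),\qquad0<\theta\le2s.\tag{7}$$

*Proof.* The identity follows by differentiation. The bounds $\eta\ge\epsilon$ and $\theta\le2s$ follow from the monotonicity of $z/(1+z)$ and of $(1+z)^{-n/2}$.

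Since $n\ge2$, the function $(1+z)^2\varpi/z$ is nonincreasing, so that $B\le(1+z)\varpi/z$. The function $2(B-A)-B/(1+z)$ vanishes at infinity and has derivative $(1+z)^{-2}\big(B-(1+z)\varpi/z\big)\le0$. It is therefore nonnegative, which is the remaining bound. ∎

A function $h=H(z)$ satisfies $\mathcal Lh=0$ if and only if $\tau=\frac12\nabla z$ satisfies
$$\operatorname{div}_a\tau=\Big(\frac n{1+z}+\frac\delta z\Big)|\tau|^2.\qquad\text{In that case}\quad\mathcal L\big(A_i(z)\big)=\frac{4\varpi|\tau|^2}{d_i^2}.\tag{8}$$

Let $\mathbb D=\mathbb D(x_0,r)$ be a closed ball of $\mathbb R^n$, and let $\mathbb D_r=\mathbb D(0,r)$. Set
$$S(X,z)=\frac{|x-x_0|^2}{1+z}+\frac{y^2}z.$$
The ellipsoidal coordinate $z_{\mathbb D}(X)$ is the solution of $S(X,z)=r^2$, extended by $0$ on $\mathbb D$. As in the classical theory of confocal ellipsoids, it satisfies (8). By Riesz's formulas [L, Chapter II] and the maximum principle, $\omega_{\mathbb D}$ is proportional to $(r^2-|x-x_0|^2)^{-s}$ and $h_{\mathbb D}=H(z_{\mathbb D})$. In particular $r(\mathbb D)=r$. If $T$ is a random variable with law $\mathrm{Beta}(\lambda/2,s)$, a change of variables gives
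$$h_{\mathbb D_r}(x,0)=\mathbb P\big(T|x|^2\le r^2\big).\tag{9}$$

For $f_0>0$, the measure $\rho_0=\frac n\lambda f_0\int_0^r\omega_{\mathbb D(x_0,r')}\,r'\,dr'$ is a multiple of $(r^2-|x-x_0|^2)_+^{1-s}$ and has mass $f_0r^N$. We call it the Barenblatt profile with parameters $(f_0,x_0,r)$. Differentiating with respect to $r$ shows that its potential is $U_0(X)=\Psi(X,z_{\mathbb D}(X))$, where
$$\Psi(X,z)=\frac{f_0}2\int_z^\infty\big(r^2-S(X,z')\big)\varpi(z')\,dz'=\frac{f_0}2\Big(\frac n\lambda r^2H(z)-A(z)|x-x_0|^2-B(z)y^2\Big).\tag{10}$$
Thus $\nabla U_0=-f_0\big(A(z_{\mathbb D})(x-x_0),\,B(z_{\mathbb D})\,y\big)$. On $\mathbb R^n$ we have
$$U_0\ge\Pi:=\frac{f_0}2\Big(\frac n\lambda r^2-|x-x_0|^2\Big),$$
with equality on $\mathbb D$. Consequently, if $\sigma\ge0$ has the same mass as $\rho_0$,
$$\mathcal E[\sigma]-\mathcal E[\rho_0]+\frac{f_0}2\int|x-x_0|^2\,d(\sigma-\rho_0)=\mathcal E[\sigma-\rho_0]+\int(U_0-\Pi)\,d\sigma\ge0.\tag{11}$$
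The profile $\rho_\infty$ has parameters $(1,0,1)$. It satisfies $\mathcal I=\lambda\mathcal E=\int|x|^2\rho_\infty\,dx=n/(N+2)$.

### 2.3. A gradient estimate

**Lemma 5.** *Let $\omega\ne0$ be a nonnegative compactly supported measure with $h=U^\omega\le1$. For $y>0$, define $z=H^{-1}(h)$, $\tau=\frac12\nabla z$ and $k=y\tau/z$. Then*
$$|k|^2\le k_y.\tag{12}$$

*Proof.* The equation $S=r^2$ is equivalent to
$$\frac{rz}y-\frac y{rz}=\frac{|x-x_0|^2+y^2-r^2}{ry}.$$
Hence $z_{\mathbb D}=(y/r)\exp(\mathrm d)$, where $\mathrm d$ is the signed hyperbolic distance to the hemisphere above $\mathbb D$.

Fix a point $X_*$ and a Euclidean unit vector $\mathbf v\ne\pm e$. The hyperbolic geodesic through $X_*$ with direction $\mathbf v$ runs from a point $x_-\in\mathbb R^n$ to a point $x_+\in\mathbb R^n$. It crosses orthogonally the hemispheres above the balls $\mathbb D=\{|x-x_-|\le t\,|x-x_+|\}$, $0<t<1$. As $t$ increases, $z_{\mathbb D}(X_*)$ goes from $\infty$ to $0$. We choose $t$ so that $z_{\mathbb D}(X_*)=z(X_*)$, and we note that $y\,\partial_{\mathbf v}\log(z_{\mathbb D}/y)=1$ at $X_*$.

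It suffices to prove that $\partial_{\mathbf v}(h-h_{\mathbb D})(X_*)\ge0$. Indeed, this gives $\mathbf v\cdot(2k-e)\le1$ for a dense set of directions, so $|2k-e|\le1$, which is (12).

We apply the Kelvin transform with pole $x_+$, followed by a translation and a dilation. The ball becomes $\mathbb D_1$, the point $X_*$ becomes $(0,y_*)$, and the geodesic becomes the vertical axis oriented upwards. Up to a positive factor, $h-h_{\mathbb D}$ becomes the potential $\Phi$ of a finite signed measure $\sigma$ such that
$$\sigma\ge0\ \text{ outside }\mathbb D_1,\qquad\Phi\le0\ \text{ on }\mathbb D_1,\qquad\Phi(0,y_*)=0.$$
We must show that $\partial_y\Phi(0,y_*)\ge0$.

Euler's integral gives $(y^2+|x|^2)^{-\lambda/2}=\mathbb E\,\phi(y,T|x|^2)$, where $\phi(y,q)=y^{2s}(y^2+q)^{-n/2}$. Put $c=\partial_y\log\phi(y_*,1)$ and
$$\psi(q)=(c\,\phi-\partial_y\phi)(y_*,q)=n\,y_*\,\phi(y_*,q)\Big(\frac1{y_*^2+q}-\frac1{y_*^2+1}\Big).$$
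Then $-\partial_y\Phi(0,y_*)=\mathsf k\int\mathbb E\,\psi(T|x|^2)\,d\sigma$. The function $\psi$ is positive and decreasing on $[0,1)$, and negative on $(1,\infty)$.

The function $\mathbb E\,\psi_-(T|x|^2)$ vanishes on $\mathbb D_1$, so its integral against $\sigma$ is nonnegative. By (9),
$$\int\mathbb E\,\psi_+(T|x|^2)\,d\sigma=\int_0^1|\psi'(q)|\int h_{\mathbb D_{\sqrt q}}\,d\sigma\,dq=\int_0^1|\psi'(q)|\int\Phi\,d\omega_{\mathbb D_{\sqrt q}}\,dq\le0.$$
Hence $\partial_y\Phi(0,y_*)\ge0$. ∎

### 2.4. Decomposition of a density

**Lemma 6.** *Let $\rho\in C_c^\infty(\mathbb R^n)$ be a probability density. There is an increasing family $(K_m)_{0<m<1}$ of compact subsets of $\operatorname{supp}\rho$, of positive capacity, with the following properties. If $\rho_m=\int_0^m\hat\omega_{K_{m'}}\,dm'$, then $\rho_1=\rho$, $U^{\rho_m}\in C^1(\mathbb R^n)$, and $\nabla U^{\rho_m}=\nabla U^\rho$ on $K_m$.*

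*Proof.* Let $U=U^\rho$ and $0<c<\max U$. The obstacle $U-c$ is smooth and has compactly supported positive part. By Silvestre's theorem [S], the obstacle problem for $(-\Delta)^s$ has a solution $U_c\in C^1(\mathbb R^n)$ which vanishes at infinity. This means that $U_c\ge U-c$, and that $U_c$ is the potential of a nonnegative measure supported in the compact set $K^c=\{U_c=U-c\}$. On this set $\nabla U_c=\nabla U$.

Let $c<c'$. The domination principle gives $U_c\le U$, $U_c\le\max U-c$ and $U_c\le U_{c'}+c'-c$. The last bound implies $K^{c'}\subset K^c$. The same principle gives
$$(c'-c)\,h_{K^{c'}}\le U_c-U_{c'}\le(c'-c)\,h_{K^c},$$
because the first inequality holds on $K^{c'}$ and the second holds on $K^c$ up to a polar set. Taking Riemann sums, we get
$$U_c=\int_c^{\max U}h_{K^{c'}}\,dc',\qquad U=\int_0^{\max U}h_{K^{c'}}\,dc'.$$
The same identities hold for the corresponding measures.

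In particular, $U-U_c$ is the potential of a nonnegative measure bounded by $\rho$. It is strictly subharmonic outside $\operatorname{supp}\rho$ and attains its maximum on $K^c$, so $K^c\subset\operatorname{supp}\rho$. It remains to replace the parameter $c$ by the mass $m=\int_c^{\max U}\omega_{K^{c'}}(K^{c'})\,dc'$. ∎

## 3. A carré du champ identity and the optimal inequality

### 3.1. The pointwise identity

Let $h,z,\tau,k$ be as in Lemma 5, and let $U$ be another potential. In the half-space we define
$$V_i=-\frac{\partial_iU}{A_i(z)},\qquad f=\frac{V_y}y,\qquad b_i=\frac{V_i}{d_i},\qquad\gamma=b\cdot\tau,\qquad g=f-\gamma,$$
$$w_{il}=b_i\tau_l-\tau_ib_l,\qquad Z_{il}=\partial_lV_i-\gamma\,\delta_{il}-w_{il}.$$
We denote the rows of $Z$ by $Z_i$ and write $|w|^2=\sum_{i<l}w_{il}^2=|b|^2|\tau|^2-\gamma^2$. If $h=h_{\mathbb D}$ and $U=U_0$, then $V=f_0(x-x_0,y)$, and $g$, $w$ and $Z$ vanish.

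The function $P=\sum_iA_iV_i^2$ coincides with $|\nabla_xU|^2$ where $h=1$. We show in the Appendix that
$$\tfrac12\mathcal LP=\sum_iA_i|Z_i|^2+aBg^2+\sum_{i<l}(2\varpi-A_i-A_l)\,w_{il}^2.\tag{13}$$
This is nonnegative if $a\ge0$, but it has no sign if $a<0$. We therefore introduce the vector fields
$$j=f^2e-2f\,(\gamma e+b_y\tau-\tau_yb)+\big(2\,\tau\otimes\tau-|\tau|^2\,\mathrm{Id}\big)\big(2b_yb-|b|^2e\big),$$
$$J=\tfrac12(1-h)\nabla P+\tfrac12P\,\nabla h-(1-h)\,B\,y\,j.$$
The field $j$ is designed so that its divergence involves no second derivative of $h$ other than $\Delta h$.

**Lemma 7.** *Define $\mathcal Q$ by $\operatorname{div}_aJ=(1-h)B\,\mathcal Q$. There is $\kappa_0(n,s)>0$ such that*
$$(1+z)\,\mathcal Q\ge\kappa_0\Big(g^2+|w|^2+y^2|\nabla f|^2+\eta\sum_{i\le n}|Z_i|^2\Big).\tag{14}$$

The proof is given in the Appendix. We set $\mathcal R[U,h]=\int(1-h)B\,\mathcal Q\,d\mu\ge0$.

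### 3.2. An inequality for one equilibrium measure

**Proposition 8.** *Let $K$ be a compact set of radius $r>0$. Let $\sigma\ge0$ be a measure of mass $m$ supported in $K$, and assume that $U=U^\sigma\in C^1(\mathbb R^n)$. Then*
$$\int|\nabla_xU|^2\,d\omega_K\ge\lambda\,m^2r^{-N}+2\,\mathcal R[U,h_K].\tag{15}$$

*Proof.* We first consider nonnegative $\sigma,\omega\in C_c^\infty$ such that $h=U^\omega\le1$ and $h=1$ on a compact neighborhood $K'\subset\mathbb R^n$ of $\operatorname{supp}\sigma$. With $r$ defined by $\int\omega\,dx=\frac{\lambda N}nr^\lambda$, we claim that
$$\int\frac{|\nabla_xU|^2}{A(z)}\,\omega\,dx\ge\lambda\,m^2r^{-N}+2\,\mathcal R[U,h].\tag{16}$$
To prove this we integrate $\operatorname{div}_aJ$ over $\{|X|<M,\ y>\varepsilon\}$, and let $\varepsilon\to0$ and then $M\to\infty$.

*The flux at infinity.* As $|X|\to\infty$,
$$z\sim|X|^2/r^2,\qquad A\sim B\sim\lambda\mathsf k\,z^{-N/2},\qquad P\sim\lambda m^2r^{-N}\,\mathsf k|X|^{-\lambda},$$
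and these expansions may be differentiated. Moreover $f\to mr^{-N}$ and $b\otimes\tau-f\,X\otimes X/|X|^2\to0$, which implies $j\to0$. Only the term $\frac12\nabla P$ contributes in the limit, and the outgoing flux tends to $-\frac12\lambda m^2r^{-N}$.

*The flux through $y=\varepsilon$.* On bounded sets, $A\asymp1$, $B\asymp\varpi\asymp z^{s-1}$ and $1-h\asymp z^s$. We have
$$\tfrac12\partial_yP=-V\cdot\nabla\partial_yU+\varpi\,\tau_y\,V\cdot b,$$
and the last term is nonnegative by (12). We also have $|j|\lesssim f^2+|b|^2|\tau|^2$. We distinguish two cases.

- *Case $x\in K'$.* Here $\omega$ is a positive multiple of $(-\Delta)^sh$, which is positive at a maximum point. Hence $1-h\asymp y^{2s}$ and $z\asymp y^2$. The quantities $\partial_yU$, $\nabla_x\partial_yU$ and $y\,\partial_y^2U$ are $O(y^{-a})$. It follows that $f$ and $V$ are bounded. Since $|\tau|\le z/y$ by (12), $j$ is bounded too.
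- *Case $x\notin K'$.* Here $U$ is smooth and even in $y$. Thus $f=O(z^{1-s})$, $V_y=O(y)$ and $V\cdot\nabla\partial_yU=O(y)$. Moreover $|b_y||\tau|\le|f|$ and $|\tau|\lesssim z^{1-s}(1+y^{-a})$.

In both cases,
$$y^a(1-h)\big(|V\cdot\nabla\partial_yU|+By|j|\big)+BV_y^2=O(y^{2s}+y^\delta).$$
Since $y^a\partial_yh\to-\mathsf c\,\omega$ uniformly, the upper limit of the outgoing flux through $y=\varepsilon$ is at most $\frac12\int|\nabla_xU|^2A(z)^{-1}\omega\,dx$. This proves (16).

In the general case, let $\tilde K$ be a finite union of closed balls containing $K$ in its interior. Then $h_{\tilde K}$ is continuous and equal to $1$ on $\tilde K$. We apply (16) to mollifications of $\omega_{\tilde K}$ and $\sigma$. As the mollification parameter tends to $0$, $z\to0$ uniformly on the support of the mollified equilibrium measure. We then let $\tilde K$ decrease to $K$. In both limits the left-hand side converges, because $\nabla_xU$ is continuous. The potentials converge with all their derivatives locally in $\{y>0\}$, and Fatou's lemma applies to $\mathcal R$. ∎

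### 3.3. Proof of Theorem 2

Let $\rho\in C_c^\infty$ be a probability density, decomposed as in Lemma 6. Put
$$r_m=r(K_m),\qquad\phi(m)=\big(m\,r_m^{-N}\big)^{\lambda/N},\qquad d\nu=\frac nN\,m^{2/N}dm,\qquad p=2+\frac2\lambda.$$
Note that $\nu([0,1])=n/(N+2)$. The potential of $\hat\omega_{K_m}$ equals $\frac n{\lambda N}r_m^{-\lambda}$ almost everywhere with respect to $\rho_m$. Therefore
$$\lambda\,\mathcal E[\rho_m]=\int_0^m\phi\,d\nu,\qquad\mathcal I[\rho]=\int_0^1\phi^p\,d\nu+\int_0^1\mathfrak e(m)\,dm,\tag{17}$$
where, by Proposition 8,
$$\mathfrak e(m):=\int|\nabla_xU^{\rho_m}|^2d\hat\omega_{K_m}-\frac nN\,m^2r_m^{-2\lambda-2}\ge\frac{2\,\mathcal R[U^{\rho_m},h_{K_m}]}{\omega_{K_m}(K_m)}\ge0.\tag{18}$$
Jensen's inequality gives (5). Since $\phi^p-1-p(\phi-1)\ge(\phi-1)^2$, identities (3) and (17) also give
$$\mathfrak d[\rho]\ge\int_0^1(\phi-1)^2d\nu+\int_0^1\mathfrak e(m)\,dm.\tag{19}$$

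A general $\rho\in\mathscr P$ is approximated by mollification followed by truncation. This yields probability densities $\rho^i\in C_c^\infty$, bounded in $L^\infty$, such that $\rho^i\to\rho$ in $L^1$, $U^{\rho^i}\to U^\rho$ uniformly, and $\nabla U^{\rho^i}\to\nabla U^\rho$ in $L^2$. The functionals $\mathcal E$ and $\mathcal I$ converge, and so does the second moment if it is finite. This proves (5) and $\mathcal D\ge2\mathcal F$. The same approximation justifies the virial identity used in (3).

Barenblatt profiles achieve equality by Section 2.2. Conversely, assume equality for $\rho$, and let $U=U^\rho$. We use the parameter $c$ from the proof of Lemma 6. By (17) and (18), the remainders $\mathcal R_i(c)$ associated with $\rho^i$ satisfy $\int\mathcal R_i(c)\,dc\to0$. For almost every $c\in(0,\max U)$ we thus have $\mathcal R_i(c)\to0$ along a subsequence.

The corresponding contact sets remain bounded. Hence the measures solving the obstacle problems, and the equilibrium measures of the contact sets, converge weakly along a further subsequence, to $\sigma$ and $\omega$ respectively. In the half-space, the limits satisfy
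$$U-c\le U^\sigma\le U,\qquad U^\sigma/\max U\le h:=U^\omega\le1.$$
In particular neither limit is zero, and $\mathcal R[U^\sigma,h]=0$ by Fatou's lemma.

By (14), $g$, $w$, $\nabla f$ and the horizontal rows of $Z$ vanish. Hence $V=f\,(x-x_0,y)$ for a constant $f>0$, and $\tau=fb/|b|^2$. These relations imply that $S(X,z(X))$ has zero gradient. Therefore $z=z_{\mathbb D}$ for a ball centered at $x_0$, and $\sigma$ is a Barenblatt profile. Letting $c\to0$, we see that $U$ is a nonzero uniform limit of Barenblatt potentials. Their parameters necessarily converge, so $\rho$ is a Barenblatt profile. ∎

## 4. Stability

### 4.1. Stability for one equilibrium measure

In this subsection, constants depend only on $n$, $s$ and $R\ge1$.

**Proposition 9.** *In the setting of Proposition 8, assume that $K\subset\mathbb D_R$, $r\ge1/R$, $m\in[\frac12,1]$, and that $\sigma$ has a bounded density. Let $\bar x$ be the barycenter of $\sigma$, and let $\rho_0$ be the Barenblatt profile with parameters $(mr^{-N},\bar x,r)$. If $\mathcal R=\mathcal R[U,h_K]$ is small enough, then*
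$$\int|x-\bar x|^2d\hat\omega_K-\frac nN\,r^2\lesssim\mathcal R,\qquad\mathcal E[\sigma-\rho_0]+\int(U_0-\Pi)\,d\sigma\lesssim\mathcal R.\tag{20}$$

*Proof.* Write $h=h_K$ and $\omega=\omega_K$. Let $\Omega=\mathbb D_{8R}\times(0,8R)$, and let $\mathcal S=\{3R<|X|<6R,\ y>0\}$.

Since $h\le h_{\mathbb D_R}$ and $r\ge1/R$, we have $y^2\lesssim z\lesssim1$ on $\Omega$ and $z\asymp1$ on $\mathcal S$. On $\Omega$ we thus have
$$A\asymp1,\qquad B\asymp\varpi\asymp z^{s-1},\qquad1-h\asymp z^s,\qquad|\nabla h|\asymp z^{s-1}|\tau|.$$
By (14),
$$\int_\Omega\Big(z^{2s-1}\big(g^2+|w|^2+y^2|\nabla f|^2\big)+z^s\sum_{i\le n}|Z_i|^2\Big)d\mu\lesssim\mathcal R.\tag{21}$$

We shall use two inequalities which require no regularity of $K$.

The first is of Hardy type. Let $\Lambda=y^a$ or $\Lambda=y^az^{2s-1}$. By (12), $0\le y\,\partial_y\log z\le2$, so that $\partial_y(y\Lambda)\ge\min(2s,\delta)\,\Lambda$. We integrate by parts along vertical lines, where the boundary term at the bottom has a favorable sign. We then apply the Poincaré inequality on $\Omega^+=\Omega\cap\{y>R\}$. This gives
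$$\int_\Omega\Lambda\,|\phi-\bar\phi|^2dX\lesssim\int_\Omega\Lambda\,y^2|\nabla\phi|^2dX,\tag{22}$$
where $\bar\phi$ is the mean of $\phi$ on $\Omega^+$.

The second is Caccioppoli's inequality
$$\int|\nabla h|^2\phi^2d\mu\le4\int(1-h)^2|\nabla\phi|^2d\mu,\tag{23}$$
valid for $\phi\in C^1(\{y>0\})$ with bounded support. It follows by testing $\mathcal Lh=0$ with $(1-h)\phi^2$ on $\{y>\varepsilon\}$, since $\partial_yh\le0$.

*Step 1: $V$ is close to an affine field.* Let $f_0$ be the mean of $f$ on $\Omega^+$. The formula for $\partial_yU$ shows that $f_0\asymp1$. Choose $x_0$ so that
$$E=(V_1,\dots,V_n)-f_0\,(x-x_0)$$
has zero mean on $\Omega^+$; then $|x_0|\lesssim1$. We have
$$\partial_lE_i=(f-f_0-g)\,\delta_{il}+w_{il}+Z_{il}.$$
We apply (22) to $f$, and then to $E$, using (21) and $y^2\lesssim z^s\lesssim z^{2s-1}$. We then apply (23) to $E$ multiplied by a cutoff function. The result is
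$$\int_\Omega\big(z^{2s-1}(f-f_0)^2+|E|^2+z^s|\nabla E|^2\big)d\mu+\int_{|X|<6R}|\nabla h|^2|E|^2d\mu\lesssim\mathcal R.\tag{24}$$

Define
$$b^0=\Big(\frac{x-x_0}{1+z},\frac yz\Big),\qquad\mathcal N=1-2\,b^0\cdot\tau+|b^0|^2|\tau|^2=(1-b^0\cdot\tau)^2+|b^0\wedge\tau|^2.$$
Since $b-f_0b^0=\big(E/(1+z),\,(f-f_0)\,y/z\big)$ and $|k|\le1$, we have
$$\mathcal N\lesssim g^2+|w|^2+(f-f_0)^2+|\tau|^2|E|^2.$$
As $z^{2s-1}|\tau|^2\lesssim|\nabla h|^2$, it follows that
$$\int_{|X|<6R}z^{2s-1}\mathcal N\,d\mu\lesssim\mathcal R.\tag{25}$$
From now on $S$ stands for the function $S(X,z(X))$. It satisfies $|\nabla S|^2=4|b^0|^2\mathcal N$.

*Step 2: identification of the parameters.* Let $r_0^2$ be the $\mu$-mean of $S$ on $\mathcal S$, so that $r_0\asymp1$. By (25) and the weighted Poincaré inequality on $\mathcal S$, the function $S-r_0^2$ is $O(\sqrt{\mathcal R})$ in $H^1(\mathcal S,\mu)$. Since $S$ is uniformly Lipschitz on $\mathcal S$, this function is also uniformly small.

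Let $z_0$ be the ellipsoidal coordinate of $\mathbb D(x_0,r_0)$. On $\mathcal S$, the functions $z$ and $z_0$ are obtained by inverting the same smooth map $z'\mapsto S(X,z')$ at the values $S$ and $r_0^2$. Hence $z_0\asymp1$ on $\mathcal S$, and
$$\int_{\mathcal S}\big(|S-r_0^2|^2+|z-z_0|^2+|\nabla(z-z_0)|^2\big)d\mu\lesssim\mathcal R.\tag{26}$$
In particular, $\mathbb D(x_0,r_0)$ lies either inside or outside the shell.

For the moment let $U_0$ be the Barenblatt potential with parameters $(f_0,x_0,r_0)$. By (24) and (26), $\nabla(h-H(z_0))$ and $\nabla(U-U_0)$ are $O(\sqrt{\mathcal R})$ in $L^2(\mathcal S,\mu)$.

Fix a radial cutoff $\chi(X)$, equal to $1$ for $|X|\le4R$ and to $0$ for $|X|\ge5R$. Let $\sigma'$ be a measure which does not charge the shell, let $\phi\in\{1,x_1,\dots,x_n\}$, and let $c$ be a constant. By (6) and a horizontal integration by parts,
$$\int\chi\,\phi\,d\sigma'=\int\big(\phi\,\nabla U^{\sigma'}-(U^{\sigma'}-c)\nabla\phi\big)\cdot\nabla\chi\,d\mu.$$
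We apply this to $h-H(z_0)$ and to $U-U_0$. It shows that the ball lies inside the shell, and that
$$|r-r_0|+|m-f_0r_0^N|+|m\bar x-f_0r_0^Nx_0|\lesssim\sqrt{\mathcal R}.$$
The weights $z^{2s-1}$ and $|\nabla h|^2$ have bounded $\mu$-integrals on $\Omega$. Estimates (24)–(26) therefore remain true if we replace $(f_0,x_0,r_0)$ by $(mr^{-N},\bar x,r)$. We make this replacement from now on.

*Step 3: the second moment.* Let $\Psi$ stand for $\Psi(X,z(X))$. By (7), (8) and (10),
$$\nabla\Psi=-f_0\big(A\,(x-\bar x),\,By\big)+f_0\,\varpi\,(S-r^2)\,\tau,\qquad\mathcal L\Psi=-2f_0\,\varpi\,\mathcal N.$$
On $\Omega$, the function $S$ is bounded and $|\Psi-\Pi|\lesssim1-h$.

We have $U_0=\Psi(X,z_0)$ and $\partial_z\Psi(X,z_0)=0$. On $\mathcal S$, both $\Psi-U_0$ and its gradient are therefore bounded by a multiple of $|z-z_0|^2+|\nabla(z-z_0)|^2$. Set $\tilde\Psi=\chi\Psi+(1-\chi)U_0$. By (25) and (26),
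$$\int(1-h)\,|\mathcal L\tilde\Psi|\,d\mu\lesssim\mathcal R.$$

We now apply the divergence theorem to $(1-h)\nabla\tilde\Psi+\tilde\Psi\nabla h$. The outgoing flux at infinity is $-m$. On bounded sets, $y^a(1-h)By=O(y^{2s}+y^\delta)$. Since $\omega$ has finite energy,
$$\int(1-h(\cdot,y))\,\omega*\varphi_y\,dx\longrightarrow\int(1-h)\,d\omega=0\qquad\text{as }y\to0.$$
Hence the outgoing flux through $y=\varepsilon$ tends to $\int\Pi\,d\omega$. We obtain
$$\frac{f_0}2\,\omega(K)\Big(\int|x-\bar x|^2d\hat\omega_K-\frac nN\,r^2\Big)=m-\int\Pi\,d\omega=-\int(1-h)\,\mathcal L\tilde\Psi\,d\mu\lesssim\mathcal R.$$
This is the first estimate in (20). Since $U_0\ge\Pi$, it also gives
$$\int(1-h)\,d\rho_0=m-\int U_0\,d\omega\lesssim\mathcal R.\tag{27}$$

*Step 4: the entropy.* We have
$$\nabla(U-\Psi)=-\big(AE,\ B\,(f-f_0)\,y\big)-f_0\,\varpi\,(S-r^2)\,\tau.$$
The first term is controlled by (24), because $B^2y^2\lesssim z^{2s-1}$. For the second, we use $\varpi|\tau|\asymp|\nabla h|$ and apply (23) to $S-r^2$ multiplied by a cutoff which varies only in $\mathcal S$. Since $|b^0|^2\lesssim1/z$, we have $(1-h)^2|\nabla S|^2\lesssim z^{2s-1}\mathcal N$, so (25) and (26) apply.

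Thus $\nabla(U-\Psi)$ is $O(\sqrt{\mathcal R})$ in $L^2(\{|X|<5R\},\mu)$. Let $c$ be the $\mu$-mean of $U-\Psi$ on $\{4R<|X|<5R\}$, and let $W=\chi\,(U-\Psi-c)$. Then $\int|\nabla W|^2d\mu\lesssim\mathcal R$.

At $y=0$ we have $\Psi=\Pi$ almost everywhere on $K$, and $U_0=\Pi$ on $\operatorname{supp}\rho_0$. The measures $\sigma$ and $\rho_0$ have the same mass. Therefore
$$\int W\,d(\sigma-\rho_0)=2\,\mathcal E[\sigma-\rho_0]+\int(U_0-\Pi)\,d\sigma+\int(\Psi-\Pi)\,d\rho_0.$$
By (6), the left-hand side is at most $\frac12\int|\nabla W|^2d\mu+\mathcal E[\sigma-\rho_0]$. By (27), the last term on the right is $O(\mathcal R)$. This proves the second estimate in (20). ∎

### 4.2. Proof of Theorem 1

The upper bound in (4) holds because $\mathcal F\ge0$. Since $\mathcal D=2\mathcal F+\mathfrak d$, it suffices to show that $\mathcal F[\rho]\lesssim\mathfrak d[\rho]$. By mollification, and after enlarging $R$, we may assume that $\rho\in C_c^\infty$.

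By (17) and (19), $\mathcal F[\rho]\le\mathcal E[\rho]+R^2/2\lesssim1+\mathfrak d[\rho]$. We may therefore assume that $\mathfrak d[\rho]$ is small.

Let $\bar x_m$ be the barycenter of $\rho_m$. For $q>0$ define
$$\mathcal F_q(m)=\mathcal E[\rho_m]+\frac q2\int|x-\bar x_m|^2d\rho_m-\Big(\frac1\lambda+\frac12\Big)q^{\lambda/N}\nu([0,m]).$$
This is the left-hand side of (11) for $\sigma=\rho_m$, $f_0=q$ and $x_0=\bar x_m$. Hence $\mathcal F_q(m)\ge0$. Since $\rho$ is centered, $\mathcal F_1(1)=\mathcal F[\rho]$.

Let $m\in[\frac12,1)$ be such that $\mathfrak e(m)+(\phi(m)-1)^2$ is small. Then $r_m$ is bounded from below, and $\rho_m\le\rho$ is bounded. After a further enlargement of $R$, Proposition 9 applies to $(K_m,\rho_m)$, with $\mathcal R\lesssim\mathfrak e(m)$ by (18).

By (19), there is $m_0\in[\frac12,1)$ with $\mathfrak e(m_0)+(\phi(m_0)-1)^2\lesssim\mathfrak d[\rho]$. Put $q=m_0r_{m_0}^{-N}$. Then $(q-1)^2\lesssim\mathfrak d[\rho]$, and the second estimate in (20) gives $\mathcal F_q(m_0)\lesssim\mathfrak d[\rho]$. The function $q'\mapsto\mathcal F_{q'}(m_0)$ is nonnegative and has bounded second derivative near $1$. Hence
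$$\mathcal F_1(m_0)\le\mathcal F_1(m_0)+\mathcal F_{2q-1}(m_0)\le2\mathcal F_q(m_0)+C(q-1)^2\lesssim\mathfrak d[\rho].$$

It remains to pass from $m_0$ to $1$. The derivative of $m\mapsto\int|x-\bar x_m|^2d\rho_m$ is $\int|x-\bar x_m|^2d\hat\omega_{K_m}$, and $r_m^2=m^{2/N}\phi^{-2/\lambda}$. By (17), for almost every $m$,
$$\frac d{dm}\mathcal F_1(m)=\frac nN\,m^{2/N}\Big(\frac{\phi-1}\lambda+\frac{\phi^{-2/\lambda}-1}2\Big)+\frac12\Big(\int|x-\bar x_m|^2d\hat\omega_{K_m}-\frac nN\,r_m^2\Big).$$
For $m\ge\frac12$, the bound $r_m\le R$ keeps $\phi$ away from $0$, so the first term is $O((\phi-1)^2)$. The second term is at most $C\,\mathfrak e(m)$ by (20) when $\mathfrak e(m)+(\phi-1)^2$ is small, and it is at most $2R^2$ in all cases. Thus
$$\frac d{dm}\mathcal F_1(m)\lesssim\mathfrak e(m)+(\phi(m)-1)^2.$$
Integrating over $(m_0,1)$ and using (19), we obtain $\mathcal F[\rho]\lesssim\mathfrak d[\rho]$. ∎

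### 4.3. Proof of Corollary 3

On compact subintervals of $(0,\infty)$, both $\nabla U^\rho$ and $\rho\nabla U^\rho$ are square integrable in space and time. Mollifying (1) in space therefore gives $\frac d{dt}\mathcal E=-\mathcal I$. The barycenter is conserved, and the virial identity gives $\frac d{dt}\int|x|^2\rho\,dx=2\lambda\mathcal E$.

In the rescaled variables, these identities read $\frac d{d\mathsf t}\mathcal F[\varrho]=-\mathcal D[\varrho]$. Moreover $\varrho(\mathsf t)\in\mathscr P$ for almost every $\mathsf t$, and $\limsup_{\mathsf t\to0}\mathcal F[\varrho(\mathsf t)]\le\mathcal F[\rho(0)]$. The two decay rates follow from Theorems 2 and 1, respectively.

For the Wasserstein distance we use the argument of [OV]. The metric speed of $\varrho$ is at most $\sqrt{\mathcal D}$ [AGS, Theorem 8.3.1], and $\sqrt{\mathcal D}\le-\frac d{d\mathsf t}\sqrt{2\mathcal F}$ as long as $\mathcal F>0$. Since $\varrho(\mathsf t)\to\rho_\infty$ in $\dot H^{-s}$, integration over $(\mathsf t,\infty)$ gives $W_2(\varrho(\mathsf t),\rho_\infty)\le\sqrt{2\mathcal F[\varrho(\mathsf t)]}$.

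Finally, if $s>1/2$, then $\lambda+1<n$ and
$$\|\nabla U^\rho\|_\infty\le C\|\rho\|_\infty^{(\lambda+1)/n}\le C\,t^{1/N-1}.$$
The support of $\rho(t)$ therefore moves by at most $Ct^{1/N}$, and the support of $\varrho$ stays bounded. ∎

## 5. Concluding remarks

The translated profiles $\rho_\infty(\cdot-e^{-\mathsf t}x_0)$ solve (2) and satisfy $\mathcal D=2\mathcal F=e^{-2\mathsf t}|x_0|^2$. The rate $2$ in Corollary 3 is therefore optimal, and the centering cannot be dropped in Theorem 1.

The constant $\kappa$ must tend to $0$ as $R\to\infty$. To see this, take $\rho=(1-\varepsilon)\rho_\infty+\varepsilon\psi$, where $\psi$ is a smooth even probability density supported in $\{R-1\le|x|\le R\}$. As $\varepsilon\to0$, both $\mathcal D/\varepsilon$ and $2\mathcal F/\varepsilon$ tend to $R^2+O(R)$.

The proof of Theorem 1 involves no compactness argument, so $\kappa$ can in principle be computed, but we have not determined its optimal value. We also leave open whether the weaker estimate in $\dot H^{-s}$ has a version that is uniform in $R$.

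Our identity differs from the Bakry–Émery computation in that it takes place in the half-space and not along the flow. It does not decide whether $e^{2\mathsf t}\,\mathcal D[\varrho(\mathsf t)]$ is nonincreasing, which is the remaining question in [CHSV, Section 2].

## Appendix. Proof of (13) and of Lemma 7

**The Bochner formula.** The matrix $\partial_l(A_iV_i)=A_i\partial_lV_i-2\varpi b_i\tau_l$ equals $-D^2U$. It is thus symmetric, with trace $-aBf$. In view of (7), this means that
$$A_iZ_{il}-A_lZ_{li}=(2\varpi-A_i-A_l)\,w_{il},\qquad\sum_iA_iZ_{ii}+aBg=0.\tag{28}$$
We have $\mathcal L\,\partial_iU=0$ for $i\le n$, and $\mathcal L\,\partial_yU=a\,\partial_yU/y^2$. We also have
$$\mathcal L(A_iV_i^2)=2A_i|\nabla V_i|^2+2V_i\,\mathcal L(A_iV_i)-V_i^2\,\mathcal LA_i.$$
Together with (8), these relations give
$$\tfrac12\mathcal LP=\sum_iA_i|\nabla V_i|^2+aBf^2-2\varpi\,(\gamma^2+|w|^2).$$
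Substituting $\partial_lV_i=\gamma\delta_{il}+w_{il}+Z_{il}$ and using (28), we obtain (13).

**An adapted frame.** Let $\mathbf n=zb/y$. Then $\mathbf n\otimes k=b\otimes\tau$ and $\mathbf n_y=f$. Let
$$u=ge-b_y\tau+\tau_yb,\qquad\text{so that}\qquad y\nabla f=Z_y-u.$$
At a given point, we choose horizontal coordinates in which $k$ and $\mathbf n$ have only the components $(1,2,y)$:
$$k=(\xi,0,\zeta),\qquad\mathbf n=(\alpha,\beta,f).$$
We put
$$\ell=|k|^2,\qquad v=f\xi-\alpha\zeta,\qquad G=g^2+v^2,$$
$$F=\zeta g^2-2\xi gv+(1-\zeta)v^2,\qquad\varsigma=\zeta g-\xi v=(\zeta-\ell)f.$$
By (12), $\ell\le\zeta\le1$ and $\xi^2\le\zeta(1-\zeta)$. Hence $F\ge0$ and $\varsigma^2\le\zeta G$.

We have $\gamma=\alpha\xi+f\zeta$ and $u=(-v,\zeta\beta,g)$. The entries of $w$ are $w_{y1}=v$, $w_{y2}=-\zeta\beta$ and $w_{21}=\xi\beta$. Finally,
$$j_y=g^2-v^2+(\xi^2-\zeta^2)\beta^2,\qquad k\cdot j=F-v^2-\zeta\ell\beta^2.$$

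**The divergence of $j$.** We regard $j$ as a polynomial in $(f,b,\tau)$ and set $\Theta_{il}=-\frac y{2z}\,\partial j_l/\partial b_i$. The rows with $3\le i\le n$ are $\Theta_i=-\varsigma\,e_i$. The block with indices $(1,2,y)$ is
$$\begin{pmatrix}-\zeta g-\xi v&0&\xi g-\zeta v\\2\xi\zeta\beta&-\varsigma&(\zeta^2-\xi^2)\beta\\\xi g-\zeta v&\ell\beta&\zeta g+\xi v\end{pmatrix}.$$

We have $\partial j/\partial f=2u$. Since $\tau$ is a gradient, the terms of $\operatorname{div}j$ that contain derivatives of $\tau$ add up to $-2(b\cdot u)\operatorname{div}\tau$. By (8),
$$\frac{y^2}z\operatorname{div}\tau=(n\epsilon+\delta)\,\ell-a\zeta.$$
Also $d_i\,\partial_lb_i=Z_{il}+\Sigma_{il}$, where $\Sigma=\gamma\,\mathrm{Id}-\mathbf n\otimes k-k\otimes\mathbf n$. Therefore
$$\frac y2\operatorname{div}j=u\cdot(Z_y-u)-(\mathbf n\cdot u)\big((n\epsilon+\delta)\ell-a\zeta\big)-\epsilon\sum_{i\le n}\Theta_i\cdot(Z_i+\Sigma_i)-\Theta_y\cdot(Z_y+\Sigma_y).$$
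Direct multiplication gives
$$\Theta_y\cdot\Sigma_y=-\ell\,\mathbf n\cdot u,\qquad\sum_{i\le n}\Theta_i\cdot\Sigma_i=-\ell\,\mathbf n\cdot u-(n-1)\,\varsigma\gamma,$$
$$(\zeta-\ell)\,\mathbf n\cdot u=F+\zeta(\zeta-\ell)\beta^2,\qquad\ell\,\mathbf n\cdot u-\varsigma\gamma=\xi gv+\zeta v^2+\zeta\ell\beta^2.$$
Consequently,
$$\begin{aligned}\frac y2\operatorname{div}j={}&(u-\Theta_y)\cdot Z_y-\epsilon\sum_{i\le n}\Theta_i\cdot Z_i-G-\zeta^2\beta^2\\&+a\big(F+\zeta(\zeta-\ell)\beta^2\big)-(n-1)\,\epsilon\,\big(\xi gv+\zeta v^2+\zeta\ell\beta^2\big).\end{aligned}\tag{29}$$

**Completing the squares.** We have $y\nabla\log(1-h)=\theta k$ and $y\nabla\log B=-(n\eta+\delta)k$. Hence
$$\mathcal Q=\frac{\mathcal LP}{2B}-y\operatorname{div}j-\delta\,j_y+(n\eta+\delta-\theta)\,k\cdot j.$$
By (13),
$$\frac{\mathcal LP}{2B}=\eta\sum_{i\le n}|Z_i|^2+|Z_y|^2+ag^2+\big((n-2)\eta+\delta\big)\xi^2\beta^2+\big((n-1)\eta+a\big)(v^2+\zeta^2\beta^2).$$
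We insert (29), and use $\epsilon^2/\eta\le\epsilon$ together with the identities
$$\sum_{i\le n}|\Theta_i|^2=\ell G+(n-1)\varsigma^2+\ell^2\beta^2,\qquad|\Theta_y-u|^2=(1-2\zeta+\ell)G+(\zeta-\ell)^2\beta^2,$$
$$2\xi gv+2\zeta v^2=\zeta G+v^2-F.$$
Let $\delta'=\delta+\theta$, which belongs to $[\delta,2]$ by (7). We find
$$\mathcal Q\ge\eta\sum_{i\le n}\Big|Z_i+\frac\epsilon\eta\Theta_i\Big|^2+|Z_y-u+\Theta_y|^2+Q_1+Q_2\,\beta^2,\tag{30}$$
where
$$Q_1=(2\zeta-\ell-\epsilon\ell)\,G+(2-\delta'+n\eta)\,F+(\delta'-\eta)\,v^2+(n-1)\,\epsilon\,(\zeta G-\varsigma^2+v^2-F),$$
$$Q_2=2\zeta^2-\ell^2+\delta'\zeta\ell+\eta\big((n-2)\,\ell\,(1-\zeta)+\zeta^2-2\zeta\ell\big)+\epsilon\,\ell\,\big(2(n-1)\zeta-\ell\big).$$

Since $\ell\le\zeta\le1$ and $n\ge2$, (7) gives
$$Q_2\ge(1-\eta)\zeta^2\ge\tfrac12(1-\epsilon)\zeta^2,$$
$$Q_1\ge(1-\epsilon)\,\zeta G+(2-\delta')F+\big(\delta'-\tfrac12(1-\epsilon)\big)v^2.$$
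If $\delta'\ge1$, the last expression is at least $(1-\epsilon)\zeta G+\frac12v^2$. If $\delta'<1$, it is at least
$$(1-\epsilon)\big(\zeta G+F-\tfrac12v^2\big)+\delta v^2\ge\tfrac12(1-\epsilon)\big(2\sqrt\zeta\,|g|-|v|\big)^2+\delta v^2.$$
As $1-\epsilon=1/(1+z)$, in both cases
$$(1+z)\,\mathcal Q\gtrsim\zeta G+v^2+\zeta^2\beta^2\gtrsim|\Theta|^2.$$

Returning to (30), we see that $(1+z)\mathcal Q$ also controls $\eta\sum_{i\le n}|Z_i|^2$ and $|Z_y-u|^2=y^2|\nabla f|^2$. Finally, (28) gives
$$\delta\,g=-\eta\sum_{i\le n}Z_{ii}-y\,\partial_yf,\qquad\big((n-2)\eta+\delta\big)\,\xi\beta=\eta\,(Z_{21}-Z_{12}).$$
Thus $(1+z)\mathcal Q$ controls $g^2$ and $|w|^2=v^2+\zeta^2\beta^2+\xi^2\beta^2$ as well. This proves (14). ∎
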